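# Palette Sparsification for Online Edge Coloring: $(1+o(1))\Delta$ Colors in Almost-Linear Space

Claude

*Autonomous unpublished manuscript*

## Abstract

The edges of an $n$-vertex graph of maximum degree $\Delta=\omega(\log n)$ can be colored online with $(1+o(1))\Delta$ colors. The known algorithms for this task remember the entire coloring, while the known algorithms with substantially less memory lose at least a constant factor in the number of colors. We use palette sparsification to show that this loss is unnecessary.

* We give a deterministic online algorithm that uses $(1+o(1))\Delta$ colors and $n\cdot 2^{O(\sqrt{\log\Delta\log\log n})}=n^{1+o(1)}$ bits of memory under adversarial edge arrivals. For every small $\delta>0$, it can instead use $\Delta+\Delta^{1-\delta}$ colors and $\widetilde O(n\Delta^{O(\sqrt\delta)})$ bits.
* We give a randomized single-pass algorithm that colors edges from arbitrary lists of size $(1+\varepsilon)\Delta$ in $n^{1+o(1)}$ space. This is a streaming version of Kahn's theorem.
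* We prove that Vizing's bound itself cannot be reached in this much space. For an absolute constant $c>0$, coloring with $\Delta+c\sqrt\Delta$ colors takes $\Omega(n\sqrt\Delta)$ bits, even with randomization and delayed output.

## 1 Introduction

Let $G=(V,E)$ be a simple graph with $n$ vertices and maximum degree $\Delta$. An edge coloring is *proper* if edges that share a vertex get different colors. At least $\Delta$ colors are needed, and $\Delta+1$ suffice by Vizing's theorem [Viz64].

Suppose the edges arrive one by one in an adversarial order. An *online* algorithm must color each edge on arrival. A *W-streaming* algorithm may delay its decisions, but it has limited memory and writes the colors to an output that it cannot read back.

With unlimited memory, the online problem is understood to first order. Bar-Noy, Motwani, and Naor [BMN92] conjectured that $(1+o(1))\Delta$ colors suffice when $\Delta=\omega(\log n)$. Blikstad, Svensson, Vintan, and Wajc proved this [BSVW24] and later removed the randomization [BSVW25].

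With limited memory, much less is known. Behnezhad et al. [BDH+19] used $O(\Delta^2)$ colors in $\widetilde O(n)$ space, where $\widetilde O$ hides $\mathrm{polylog}\,n$ factors. This was improved to about $\Delta^{3/2}$ colors [SB24, CMZ24], and then to $\Delta^{4/3+\eta}$ for any fixed $\eta>0$ [CCZ25]. The best published algorithms with $O(\Delta)$ colors use $\widetilde O(n\sqrt\Delta)$ space [SB24, GS24].

Charikar and Liu [CL21] achieved $(1+o(1))\Delta$ colors in $\widetilde O(n)$ space, but only for *random* arrival orders. For adversarial orders, we know of no published algorithm that achieves this number of colors in even $\widetilde O(n\Delta^{0.99})$ space. This leaves the following question:

> *Can an algorithm come asymptotically close to Vizing's bound without remembering the coloring it has produced?*

We answer it affirmatively, already for deterministic online algorithms.

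### 1.1 Our Contributions

**Asymptotically Optimal Online Coloring.** Our main result is the following.

> **Result 1** (Informal – see Theorem 1). For $\Delta=\omega(\log n)$, a deterministic online algorithm can color the edges with $(1+o(1))\Delta$ colors in $n^{1+o(1)}$ space.

The number of colors is asymptotically optimal. The condition on $\Delta$ is necessary for deterministic online algorithms, regardless of memory [BMN92]. Our space bound is almost linear but not $\widetilde O(n)$. The deterministic algorithm is not time-efficient, and Remark 3.3 gives polynomial-time variants.

**Coloring from Lists.** Kahn [Kah96] proved that the edges can be colored from any lists of size $(1+o(1))\Delta$. Our method gives a single-pass version.

> **Result 2** (Informal – see Theorem 2). If every edge arrives with a list of $(1+\varepsilon)\Delta$ colors, a randomized W-streaming algorithm can color the edges from their lists in $n^{1+o(1)}$ space.

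**Getting Closer to Vizing's Bound.** Online algorithms need $\Delta+\Omega(\sqrt\Delta)$ colors [CW18, CPW19]. We show that delaying the output does not remove this obstacle unless the memory grows polynomially in $\Delta$.

> **Result 3** (Informal – see Theorem 3). Every W-streaming algorithm with $\Delta+o(\sqrt\Delta)$ colors uses $\Omega(n\sqrt\Delta)$ bits.

The space lower bound of [GS24] is $\Omega(n)$ and applies to deterministic online algorithms. We do not determine the exact trade-off between $\Delta+\sqrt\Delta$ and $\Delta+\Delta^{1-o(1)}$ colors.

| Colors | Space | Setting | Source |
|---|---|---|---|
| $(1+o(1))\Delta$ | unrestricted | online, deterministic | [BSVW25] |
| $(1+o(1))\Delta$ | $\widetilde O(n)$ | W-streaming, random order | [CL21] |
| $O(\Delta)$ | $\widetilde O(n\sqrt\Delta)$ | online, randomized | [GS24] |
| $O(\Delta\log^2\Delta)$ | $\widetilde O(n\sqrt\Delta)$ | online, deterministic | [GS24] |
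| $\Delta^{4/3+\eta}$ | $\widetilde O(n)$ | W-streaming, deterministic | [CCZ25] |
| $(1+o(1))\Delta$ | $n^{1+o(1)}$ | online, deterministic | Theorem 1 |
| lists of size $(1+\varepsilon)\Delta$ | $n^{1+o(1)}$ | W-streaming, randomized | Theorem 2 |
| $\Delta+c\sqrt\Delta$ | $\Omega(n\sqrt\Delta)$ | W-streaming, randomized | Theorem 3 |

*Table 1: Our results and the closest earlier bounds.*

### 1.2 The Role of Palette Sparsification

In palette sparsification, introduced for vertex coloring by Assadi, Chen, and Khanna [ACK19], every vertex samples a short list of colors before seeing the graph. An edge then matters only through the intersection of the lists of its endpoints. Alon and Assadi [AA20] showed that with $(1+\varepsilon)\Delta$ colors, the lists can be so short that some sampled colors are overloaded. Their key step is to prove that only a few colors are overloaded, delete these, and use the rest.

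We apply this idea to edges. Each vertex holds a few sampled lists of *labels*, where a label stands for a private palette. An edge takes a label from the intersection of two lists, after each endpoint deletes its most loaded labels. The lists cannot balance every label against an adversary who knows them, but the deletion step restores the balance on every input.

The labels are organized so that a vertex uses each label during only one *epoch* of the stream. We color each epoch recursively and then forget it. A vertex that is busy in an epoch needs many labels, but there are few such vertices, so the recursive instance is only slightly larger than the original one.

Several ingredients come from earlier work. Ghosh and Stoeckl [GS24] intersect blocks of private random palettes and derandomize by fixing the random choices. Chechik, Chen, and Zhang [CCZ25] assign nested color packages to nested time intervals and exploit the scarcity of busy vertices. Our rounding step uses a standard exponential potential [Rag88], and Lemma 4.1 is a layered induction in the style of [ABKU99]. The main new ingredient is Lemma 3.1, which handles all combinations of endpoint degrees within one set of labels while losing only a $1+o(1)$ factor.

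## 2 Preliminaries

**Notation.** We write $[t]=\{1,\dots,t\}$, and $\log$ is in base two. Graphs are simple. Algorithms make one pass and know $n$ and the degree bound $\Delta\ge2$. Space is measured in bits and includes all stored tables and all workspace.

### 2.1 Probabilistic Tools

**Proposition 2.1** (Chernoff bound). *If $Z$ is a sum of independent indicators with $\mathbb E Z\le\nu$, and $0<x\le\nu$, then $\Pr(|Z-\mathbb EZ|\ge x)\le2e^{-x^2/(3\nu)}$.*

**Proposition 2.2** ([BR94]). *Let $t\ge4$ be even. If $Z$ is a sum of $t$-wise independent indicators with $\mathbb EZ=\nu$, then $\Pr(|Z-\nu|\ge x)\le8\big((t\nu+t^2)/x^2\big)^{t/2}$ for every $x>0$.*

### 2.2 Edge Coloring without Space Constraints

**Proposition 2.3** ([BSVW25, Theorem 3.1]). *There is a deterministic online algorithm that, given $N$ and $D$, colors the edges of every $N$-vertex graph of maximum degree at most $D$ with $K=D+O(D^{15/16}\log^{1/16}N)$ colors.*

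We may assume that this algorithm uses $O(ND\log N)$ space. Consider the game in which one player presents edges and the other colors them from $[K]$. By Proposition 2.3, the coloring player has a winning strategy. Whether a position is winning can be decided by a depth-first search that stores one line of play, consisting of at most $ND$ moves. The algorithm always picks the first color that leaves a winning position.

**Proposition 2.4** ([Kah96]). *For every $\eta>0$ and every sufficiently large $D$, the edges of any graph of maximum degree at most $D$ can be properly colored from any lists of size at least $(1+\eta)D$.*

## 3 Edge Coloring in Almost-Linear Space

### 3.1 Online $(1+\varepsilon)\Delta$ Coloring

**Theorem 1.** *There is an absolute constant $c_1$ such that the following holds for every $\varepsilon\in(0,1)$, every integer $p\ge1$, and every $\Delta\ge c_1\varepsilon^{-16}\log n$. A deterministic online algorithm colors the edges of any $n$-vertex graph of maximum degree at most $\Delta$ with at most $(1+\varepsilon)\Delta$ colors, in space*
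$$n\cdot\Delta^{1/p}\cdot(\varepsilon^{-1}\log n)^{O(p)}.$$

For $\Delta=\omega(\log n)$, take $\varepsilon=\max\{1/\log n,\,(c_1\log n/\Delta)^{1/16}\}$ and $p=\lceil\sqrt{\log\Delta/\log\log n}\,\rceil$. The space is then $n\cdot2^{O(\sqrt{\log\Delta\log\log n})}$.

For fixed $\delta\le1/32$ and $\Delta\ge(c_1\log n)^2$, take $\varepsilon=\Delta^{-\delta}$ and $p=\lceil\delta^{-1/2}\rceil$. This gives $\Delta+\Delta^{1-\delta}$ colors in $\widetilde O(n\Delta^{O(\sqrt\delta)})$ space.

The theorem rests on the following lemma, which we prove in Section 4.

**Lemma 3.1** (Splitting lemma). *Let $\lambda$ be a sufficiently large integer, let $J\ge1$ be an integer, and put $M=2^J\lambda^{36}$. Suppose $N\le2^\lambda$ and $\lambda^3M\le D\le2^\lambda$. There is a deterministic online algorithm with $O(NM\lambda)$ space that, on any $N$-vertex graph of maximum degree at most $D$, cuts the stream into consecutive epochs and gives each edge one of $M$ labels, so that:*

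1. *for every vertex $v$ and label $g$, the edges at $v$ with label $g$ lie in a single epoch;*
2. *there are at most $(1+20/\lambda)D/M$ such edges;*
3. *in every epoch, there are at most $\lambda^{27}N$ pairs $(v,g)$ such that some edge at $v$ gets label $g$.*

The point is that the degree drops by a factor of almost $M$, while the growth $\lambda^{27}$ in item 3 does not depend on $J$.

We first iterate the lemma. Let $\lambda$ be the least power of two that is at least $c_0\varepsilon^{-1}\log n$, for a large absolute constant $c_0$. Put $J=\lceil(\log\Delta)/p\rceil$, so that $M\le2\Delta^{1/p}\lambda^{36}$. Define
$$N_0=n,\quad D_0=\Delta,\qquad N_{i+1}=\lambda^{27}N_i,\quad D_{i+1}=\lfloor(1+20/\lambda)D_i/M\rfloor.$$
Let $k$ be the first index with $D_k<\lambda^{17}M$.

If $k\ge1$, then $D_k\ge\lambda^{17}$. Since $D_{i+1}\le D_i/(2^J\lambda^{35})$, we have $k\le\min\{p,\log n\}$ and $\lambda^{35k}\le\Delta$. In particular $N_k\le n^2\le2^\lambda$, so Lemma 3.1 applies to $(N_i,D_i)$ for all $i<k$. Moreover,
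$$M^kD_k\le(1+20/\lambda)^k\Delta\le(1+\varepsilon/4)\Delta. \tag{1}$$

**Claim 3.2.** *A deterministic online algorithm with $O(N_kM\lambda)$ space cuts the stream into consecutive segments and gives each edge a tag in $\Omega=[M]^k$, with the following properties. For every $v$ and $\omega$, the edges at $v$ with tag $\omega$ lie in a single segment and number at most $D_k$. At most $N_k$ pairs $(v,\omega)$ occur in any segment.*

*Proof.* If $k=0$, use one segment. Otherwise, run Lemma 3.1 with parameters $(N_0,D_0)$. Within an epoch, replace each edge $\{u,v\}$ of label $g$ by $\{(u,g),(v,g)\}$. The result is a simple graph with at most $N_1$ vertices and maximum degree at most $D_1$.

Name its vertices in order of appearance, using a table with $N_0M$ entries, and feed it to a fresh copy of the next level. Discard this copy when the epoch ends. Continue for $k$ levels. The tag of an edge is its sequence of labels, and the segments are the epochs of the last level.

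The stated properties follow by induction from Lemma 3.1. One copy of each level is alive at any time, so the space is $\sum_{i<k}O(N_iM\lambda)$. ∎

The *split graph* of a segment has an edge $\{(u,\omega),(v,\omega)\}$ for each edge $\{u,v\}$ of the segment with tag $\omega$.

*Proof of Theorem 1.* Run Claim 3.2, and color the split graph of each segment with a fresh copy of Proposition 2.3. An edge with tag $\omega$ that gets color $c$ in its split graph receives the color $(\omega,c)$.

Two adjacent edges with the same tag lie in the same segment and are adjacent in its split graph. Hence the coloring is proper.

Either $D_k=\Delta$ or $D_k\ge\lambda^{17}$, and in both cases $D_k\ge\min\{c_0,c_1\}\,\varepsilon^{-16}\log n$. For large $c_0$ and $c_1$, Proposition 2.3 therefore needs at most $(1+\varepsilon/2)D_k$ colors. By (1), the total is at most $(1+\varepsilon/4)(1+\varepsilon/2)\Delta\le(1+\varepsilon)\Delta$.

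The space is $O(N_k(M+D_k)\lambda)=O(n\Delta^{1/p}\lambda^{27p+54})$. ∎

**Remark 3.3** (Running time). Exhaustive search is used in two places: for Proposition 2.3, and to find the tables of Section 4.2. Random tables work for all inputs simultaneously with probability at least $1-k2^{-\lambda}$. With such tables, coloring the split graphs greedily gives a polynomial-time online algorithm with $(2+\varepsilon)\Delta$ colors. Storing each split graph and applying Vizing's theorem [MG92] gives a polynomial-time W-streaming algorithm with $\max\{(1+\varepsilon)\Delta,\Delta+1\}$ colors. Both have the space bound of Theorem 1, and neither uses Proposition 2.3.

### 3.2 Coloring from Lists

Suppose now that each edge $e$ is followed in the stream by a list $S(e)$ from a universe of $\mathrm{poly}(n)$ colors. The lists do not depend on the random choices of the algorithm.

**Theorem 2.** *Fix $\varepsilon\in(0,1)$ and let $\Delta$ be sufficiently large. If all lists have size at least $(1+\varepsilon)\Delta$, a randomized W-streaming algorithm with $n^{1+o(1)}$ space properly colors the edges from their lists with probability at least $1-1/n$.*

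*Proof.* Run Claim 3.2. Since $|\Omega|$ is a power of two, we can store a $\lambda$-wise independent uniform hash function $f$ from colors to $\Omega$ in $O(\lambda\log n)$ bits. When $e$ gets tag $\omega$, sparsify its list to $S'(e)=\{c\in S(e):f(c)=\omega\}$.

The tags do not depend on $f$. By (1), the expected size $\nu$ of $S'(e)$ is at least $(1+\varepsilon/2)D_k$. If $k=0$, then $|S'(e)|=\nu$. Otherwise $\nu\ge\lambda^{17}$, and Proposition 2.2 with $t=\lambda$ and $x=\varepsilon\nu/8$ gives
$$\Pr\big(|S'(e)|<(1+\varepsilon/4)D_k\big)\le8\cdot2^{-\lambda}.$$
By a union bound, with probability at least $1-1/n$ this happens for no edge.

Store the current split graph and the first $\lceil(1+\varepsilon/4)D_k\rceil$ colors of each $S'(e)$. When the segment ends, color the split graph from these lists by Proposition 2.4 and exhaustive search. Two adjacent edges with the same color $c$ would both have tag $f(c)$, so they would be adjacent in one split graph. Hence the coloring is proper.

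The space is $O(N_k(M+D_k^2)\lambda)=n\Delta^{2/p}\lambda^{O(p)}$. This is $n^{1+o(1)}$ for $p=\lceil\sqrt{\log\Delta/\log\log n}\,\rceil$. ∎

## 4 The Splitting Lemma

We now prove Lemma 3.1. Throughout, $\gamma=1/\lambda$, and inequalities are claimed for sufficiently large $\lambda$. The hypotheses give $J\le\log M\le\lambda$. We have not optimized the powers of $\lambda$.

### 4.1 Warm Up: Deleting Overloaded Elements

We start with the deletion step, which we will use twice.

**Lemma 4.1.** *Let $s,t,\kappa$ be positive integers, and let $\rho>0$ and $\gamma\le1/2$. Every element of a finite set $O$ has a counter, initially zero. In each of at most $m$ rounds, a set $I\subseteq O$ with $t\le|I|\le s$ is offered. The $t$ elements of $I$ with the largest counters are deleted from $I$, and the counters of some of the remaining elements of $I$ increase by one.*

*Suppose that for every nonempty $X\subseteq O$, all but at most $\kappa|X|$ rounds satisfy*
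$$|I\cap X|\le\rho|X|+\gamma t. \tag{2}$$
*Then no counter ever exceeds $(1+2\gamma)\rho m+\kappa s(2\log|O|+4)$.*

*Proof.* Let $X_\theta$ be the set of elements whose final counter exceeds $\theta$, and put $\theta_0=\lceil(1+2\gamma)\rho m\rceil+\kappa s$. If $X=X_{\theta_0}$ had size at least $t/(2\rho)$, summing its counters would give
$$\theta_0|X|<m(\rho|X|+\gamma t)+\kappa s|X|\le\theta_0|X|,$$
which is impossible. Hence $\rho|X_\theta|+\gamma t\le t$ for every integer $\theta\ge\theta_0$.

Fix such a $\theta$ with $X_\theta\neq\emptyset$, and consider a round that satisfies (2) for $X_\theta$. At most $t$ offered elements have a current counter above $\theta$, so all of them are deleted. A counter that already exceeds $\theta$ can therefore increase only in the other rounds. There are at most $\kappa s|X_\theta|$ such increases in total.

Every element of $X_{\theta+2\kappa s}$ receives at least $2\kappa s$ of these increases. Thus $|X_{\theta+2\kappa s}|\le|X_\theta|/2$. After $\lfloor\log|O|\rfloor+1$ such steps from $\theta_0$, the set is empty. ∎

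In both applications $|O|\le M$, so $2\log|O|+4\le3\lambda$.

### 4.2 Sampling the Palettes

Set
$$h=\mu=\lambda^6,\qquad\Pi=\lambda^{12},\qquad\beta=\mu\Pi^2,\qquad q=\left\lceil\frac{(1+7\gamma)D}{2^J\Pi}\right\rceil,\qquad d=\lambda^2q.$$
Each epoch consists of $Nd$ consecutive edges, except that the last may be shorter. Since $d\le D$, there are at most $\lceil D/(2d)\rceil\le D/d\le2^J\lambda^{10}$ epochs.

**Blocks.** The label set is $[h]\times[2^J]\times[\beta]$, which has size $M$. For $0\le j\le J$, cut $[2^J]$ into intervals of length $2^j$. A *block of scale $j$* is a set $\{i\}\times T\times[\beta]$, where $T$ is one of these intervals.

For every epoch $\tau$ and scale $j$, sample a set $P_{\tau,j}$ of $h$ *public* blocks. It contains one independent uniformly random block of scale $j$ for each $i\in[h]$.

**Cells.** For every vertex $v$ and label $g$, independently sample a uniform *page* $\pi_v(g)\in[\Pi]$ and a uniform $\sigma_v(g)\in[2^J]$. For a block $B$ of scale $j$, a page $y$, and a residue $z$ modulo $2^j$, vertex $v$ has

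* the *thick cell* $\{g\in B:\pi_v(g)=y\}$, whose *width* is $2^j$;
* the *thin cell* $\{g\in B:\pi_v(g)=y,\ \sigma_v(g)\equiv z \pmod{2^j}\}$, whose *width* is $1$.

Cells of two different vertices are *opposite* if they belong to the same block and one is thick while the other is thin. If $C$ has width $w$, each label of $C$ lies in a given opposite cell with probability $1/(w\Pi)$.

**Lemma 4.2.** *With probability at least $1-2^{-\lambda}$, the sampled tables have the following properties.*

* **(T1)** *Every cell of width $w$ has at most $2w\beta/\Pi$ labels. Any two opposite cells share between $(1-\gamma)\mu$ and $(1+\gamma)\mu$ labels.*
* **(T2)** *For every cell $C$ of width $w$ and every nonempty $X\subseteq C$, fewer than $|X|$ vertices have a cell $C'$ opposite to $C$ with $|C'\cap X|>|X|/(w\Pi)+\gamma^2\mu$.*
* **(T3)** *For every nonempty set $X$ of blocks of scale $j$, fewer than $|X|$ epochs $\tau$ satisfy $|P_{\tau,j}\cap X|>2^{j-J}|X|+\gamma^2h$.*

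*Proof.* Let $\xi=2e^{-\lambda^2/6}$. There are at most $2(J+1)MN\le2^{3\lambda}$ cells in total.

The expected size of a cell is $w\beta/\Pi$, and the expected intersection of two opposite cells is $\beta/\Pi^2=\mu$. By Proposition 2.1, each condition in (T1) fails with probability at most $\xi$. So (T1) fails with probability at most $2^{7\lambda}\xi$.

For (T2), fix the table of the vertex that owns $C$, and suppose $|C|\le2w\beta/\Pi$. For fixed $X$ and $C'$, the expectation of $|C'\cap X|$ is $|X|/(w\Pi)\le2\mu$. By Proposition 2.1, a given vertex has an offending cell with probability at most $2^{3\lambda}\xi$, and these events are independent for different vertices. We take a union bound over $C$, over sets $X$ of size $x$, and over sets of $x$ vertices. The total is at most
$$2^{3\lambda}\sum_{x\ge1}\big(MN2^{3\lambda}\xi\big)^x .$$

For (T3), $|P_{\tau,j}\cap X|$ is a sum of $h$ independent indicators with mean $2^{j-J}|X|$. Each epoch offends with probability at most $\xi$, independently of the others. The same union bound gives at most $(J+1)\sum_{x\ge1}(MD\xi)^x$.

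All three bounds are $2^{-\Omega(\lambda^2)}$. ∎

The tables occupy $O(NM\lambda)$ bits, and (T1)–(T3) can be checked by enumeration within this space. The algorithm begins by finding the lexicographically first tables that satisfy them. **The rest of the proof is deterministic.**

### 4.3 The Labeling Procedure

A *type* is a pair $(j,\text{thick})$ or $(j,\text{thin})$, and its width $w$ is the width of the corresponding cells. Every vertex $v$ maintains the following data.

* For each type, it has at most one *open list* of labels and a sequence of pages *claimed* by that type. No page of $v$ is claimed by two types.
* For each type and each block of its scale, it counts the cells taken from that block.
* For each label $g$, it has two counters $F(v,g)$ and $Y(v,g)$, initially zero.

For a type of scale $j$ and width $w$, each block has $2^j/w$ suitable cells on every page. The type takes these in a fixed order from its first page, then from its second page, and so on. This defines the *next cell* of a block. Whenever the type needs another page, it claims the first unclaimed page of $v$.

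Put $\ell=(1-5\gamma)h\mu$, and define the weights
$$W(v,g)=(1+\gamma)^{Y(v,g)}\,(1+\gamma/\ell)^{-F(v,g)}.$$

> **Procedure Split**, on the arrival of an edge $e=\{u,v\}$ in epoch $\tau$.
>
> 1. **Choose a scale.** Let $x$ be the larger of the degrees of $u$ and $v$ within the current epoch, counting $e$. Let $j$ be the least scale with $x\le2^jd$, or $j=J$ if there is none. An endpoint attaining $x$ uses type $(j,\text{thick})$, and the other uses $(j,\text{thin})$.
> 2. **Open lists.** An endpoint with no open list of its type opens one as follows. It deletes from $P_{\tau,j}$ the $\gamma h$ blocks from which this type has taken the most cells. It takes the next cell of every remaining block. The new list is the union of these cells.
> 3. **Delete overloaded labels.** Let $I$ be the intersection of the two lists. Mark the $\gamma h\mu$ labels of $I$ with the largest $F(u,\cdot)$, and the $\gamma h\mu$ labels of $I$ with the largest $F(v,\cdot)$. Let $R$ consist of the first $\ell$ unmarked labels of $I$.
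> 4. **Choose a label.** Give $e$ a label $g\in R$ for which $W(u,g)+W(v,g)$ is within $1$ of the minimum over $R$. Increment $Y(u,g)$ and $Y(v,g)$. Then increment $F(u,g')$ and $F(v,g')$ for all $g'\in R$.
> 5. **Close lists.** A list of width $w$ is closed once it has served $wq$ edges. All lists are closed at the end of an epoch.

Ties are broken in a fixed way, and deletions affect only the current choice.

The two lists in Step 3 have opposite cells in at least $(1-2\gamma)h$ blocks. By (T1),
$$(1-3\gamma)h\mu\le|I|\le2h\mu,$$
so at least $\ell$ labels are unmarked. To see that the procedure is well defined, it remains to show that no vertex runs out of pages.

### 4.4 Analysis

#### Counting Lists and Pages

The times at which lists are opened, and the counts in Step 2, do not depend on the contents of the cells. We may therefore analyze them as if the supply of pages were unlimited.

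**Claim 4.3.** *The lists that one vertex opens during the whole stream have total width at most $(1+2\gamma)D/q$. The lists that all vertices open during one epoch have total width at most $3\lambda^2N$.*

*Proof.* Suppose $v$ has degree $x$ in some epoch. For each type, every list except possibly the last one serves exactly $wq$ edges. These full lists have total width at most $x/q$.

The last lists of the thin types and of type $(0,\text{thick})$ have total width at most $J+2$. If $v$ uses type $(j,\text{thick})$ with $j\ge1$, then $x>2^{j-1}d$. So the last lists of these types have total width at most $4x/d$. Altogether, the width opened by $v$ in this epoch is at most
$$\frac xq+\frac{4x}d+J+2. \tag{3}$$

Summing (3) over at most $D/d$ epochs gives at most $D/q+(J+6)D/d\le(1+2\gamma)D/q$. Summing it over the vertices in one epoch, whose degrees add up to at most $2Nd$, gives at most $N(2\lambda^2+J+10)\le3\lambda^2N$. ∎

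**Claim 4.4.** *Every vertex claims at most $\Pi$ pages.*

*Proof.* Fix a vertex $v$ and a type of scale $j$ and width $w$. Let $m$ be the number of lists of this type that $v$ opens. We apply Lemma 4.1 to the blocks of scale $j$, with one round for each opening, and with
$$s=h,\qquad t=\gamma h,\qquad\rho=2^{j-J},\qquad\kappa=2^j\lambda^2/w.$$

Suppose $j<J$. Only the first $2^jd$ edges of $v$ in an epoch can have scale $j$, so $v$ opens at most $2^jd/(wq)=\kappa$ lists of this type per epoch. By (T3), at most $\kappa|X|$ rounds violate (2) for any set $X$. If $j=J$, then $\rho=1$ and no round violates (2).

Hence this type takes at most $(1+2\gamma)2^{j-J}m+3\kappa h\lambda$ cells from any block. A page supplies $2^j/w$ cells per block, so the type claims at most
$$(1+2\gamma)\frac{mw}{2^J}+3\lambda^9+1$$
pages. By Claim 4.3, the $2(J+1)$ types together claim at most
$$(1+2\gamma)^2\frac{D}{2^Jq}+2(J+1)(3\lambda^9+1)\le\frac{(1+2\gamma)^2}{1+7\gamma}\,\Pi+\gamma\Pi\le\Pi$$
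pages. ∎

Different types use different pages, and a type never takes a cell twice. It follows that **the lists opened by a vertex are pairwise disjoint**.

#### Bounding the Load of a Label

**Claim 4.5.** *For all $v$ and $g$, we always have $F(v,g)\le(1+2\gamma)q/\Pi+6\lambda^{13}$.*

*Proof.* By disjointness, $F(v,g)$ changes only while $v$ uses the unique list $L$ containing $g$, if there is one. Let $w$ be the width of $L$. We apply Lemma 4.1 with $O=L$, with one round for each edge that $L$ serves, and with
$$m=wq,\qquad s=2h\mu,\qquad t=\gamma h\mu,\qquad\rho=\frac1{w\Pi},\qquad\kappa=1.$$

Fix a nonempty $X\subseteq L$. Apply (T2) to $X\cap C$ for every cell $C$ of $L$ that meets $X$. In total, fewer than $|X|$ vertices are exceptional for one of these sets. For an edge from $v$ to any other vertex, summing over the at most $h$ cells of $L$ gives
$$|I\cap X|\le\frac{|X|}{w\Pi}+h\gamma^2\mu=\rho|X|+\gamma t.$$
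Since the graph is simple, each exceptional vertex accounts for at most one round. So Lemma 4.1 applies and gives the claim. ∎

**Claim 4.6.** *For all $v$ and $g$, we always have $Y(v,g)\le(1+20\gamma)D/M$.*

*Proof.* The sum of all weights is initially $NM$. Consider one execution of Step 4, and let $T=\sum_{g\in R}(W(u,g)+W(v,g))$ beforehand. The chosen label contributes at most $T/\ell+1$ to this sum. Afterwards, the sum is at most
$$\frac{T+\gamma(T/\ell+1)}{1+\gamma/\ell}\le T+1,$$
and no other weight changes. Thus every weight is always at most $NM+ND\le2^{3\lambda}$.

Taking natural logarithms and using $\ln(1+\gamma)\ge\gamma/(1+\gamma)$, we get
$$Y(v,g)\le(1+\gamma)\big(F(v,g)/\ell+3\lambda^2\big).$$
Since $M=2^Jh\mu\Pi^2$, the definition of $q$ gives $q/(\Pi h\mu)\le(1+7\gamma)D/M+1$. Combining this with Claim 4.5,
$$Y(v,g)\le\frac{(1+\gamma)(1+2\gamma)(1+7\gamma)}{1-5\gamma}\cdot\frac DM+4\lambda^2\le(1+20\gamma)\frac DM,$$
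where the last step uses $D/M\ge\lambda^3$. ∎

#### Concluding the Proof

*Proof of Lemma 3.1.* All edges at $v$ with label $g$ are served by one list, and a list is open during one epoch only. This proves item 1. The number of these edges is $Y(v,g)$, so item 2 is Claim 4.6.

By (T1), a list of width $w$ has at most $2hw\beta/\Pi=2w\lambda^{24}$ labels. By Claim 4.3, the lists opened in one epoch contain at most $6\lambda^{26}N\le\lambda^{27}N$ labels in total. This proves item 3.

Besides the tables, each vertex stores $O(M)$ integers of $O(\lambda)$ bits. The weights are not stored. They are at most $2^{3\lambda}$, so they can be computed from $F$ and $Y$ to the accuracy needed in Step 4 with $O(\lambda)$-bit arithmetic. The total space is $O(NM\lambda)$. ∎

## 5 A Lower Bound Near Vizing's Theorem

**Theorem 3.** *There is an absolute constant $c>0$ such that the following holds for all sufficiently large $\Delta$ and all $n\ge2\Delta$. Suppose a randomized W-streaming algorithm colors any $n$-vertex graph of maximum degree at most $\Delta$ from a palette of at most $\Delta+c\sqrt\Delta$ colors, with success probability at least $2/3$. Then it uses more than $cn\sqrt\Delta$ bits.*

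The proof combines a counting argument with the imbalance of a random bipartition. A random imbalance of this order is also behind the online lower bound of Cohen and Wajc [CW18].

Let $c=10^{-5}$, $a=\lfloor\Delta/4\rfloor$, and $m=\lfloor n/(7a)\rfloor\ge n/(14a)$. We may assume the palette has $4a+r$ colors, where $0\le r\le3+c\sqrt\Delta$. The input consists of $m$ disjoint independent gadgets. Each has a set $X$ of $4a$ vertices and a set $H$ of $3a$ vertices, and its edges arrive in two phases.

> **Phase 1.** Every vertex of $X$ is independently joined to a uniformly random set of $2a$ vertices of $H$.
>
> **Phase 2.** The set $X$ is partitioned uniformly at random into sets $A$ and $B$ of size $2a$, and all edges between $A$ and $B$ arrive.

Phase 1 of all gadgets precedes Phase 2. The maximum degree is $4a\le\Delta$.

Suppose the algorithm has $s\le cn\sqrt\Delta$ bits of memory. Fix its coins so that it succeeds with probability at least $2/3$ on this distribution. An edge of Phase 1 is *early* if its color is output during Phase 1, and *late* otherwise.

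**Claim 5.1.** *The probability that the algorithm succeeds with more than $2s+10$ late edges is at most $0.02$.*

*Proof.* Fix Phase 2. Each of the $2^s$ memory states at the end of Phase 1 determines the set $P$ of $X$–$H$ pairs that are output afterwards. If the algorithm succeeds, then $P$ contains all late edges and consists only of edges of the graph. A fixed set $P$ consists only of edges with probability at most $(2/3)^{|P|}$. A union bound gives $2^s(2/3)^{2s+10}\le0.02$. ∎

Now fix any outcome of Phase 1 in which the output so far is a proper partial coloring and at most $2s+10$ edges are late. For a gadget and a color $i$, let $U_i\subseteq X$ be the set of vertices with an early edge of color $i$. The *imbalance* of this gadget and color is
$$b_i=\big|\,|U_i\cap A|-|U_i\cap B|\,\big|.$$

**Claim 5.2.** *With probability at least $0.9$ over Phase 2, the imbalances of all gadgets and colors sum to at least $ma^{3/2}/400$.*

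*Proof.* Since $2s+10\le ma^2/2$, at least half of the gadgets have at most $a^2$ late edges. In such a gadget, $\sum_i|U_i|\ge7a^2$. Each $|U_i|$ is at most $|H|=3a$, and there are at most $5a$ colors. So at least $a$ colors satisfy $a/2\le|U_i|\le3a$. Call these pairs of a gadget and a color *mixed*. There are at least $ma/2$ mixed pairs.

Fix a mixed pair and put $u=|U_i|$. We use the bounds $\binom uy\le2^u/\sqrt u$ and $\binom{4a}{2a}\ge2^{4a}/(2\sqrt{2a})$. For every $y$,
$$\Pr(|U_i\cap A|=y)=\frac{\binom uy\binom{4a-u}{2a-y}}{\binom{4a}{2a}}\le\frac{2\sqrt{2a}}{\sqrt{u(4a-u)}}\le\frac3{\sqrt a}.$$
Hence $\Pr(b_i<\sqrt a/100)\le0.05$ for large $a$. By Markov's inequality, with probability at least $0.9$, at least half of the mixed pairs have imbalance at least $\sqrt a/100$. ∎

*Proof of Theorem 3.* Suppose the algorithm succeeds, and consider a gadget with $z$ late edges. The Phase 2 edges of color $i$ form a matching between $A\setminus U_i$ and $B\setminus U_i$. Since there are $4a^2$ such edges over all colors,
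$$\sum_i\min\{|A\setminus U_i|,\,|B\setminus U_i|\}\ge4a^2 .$$
On the other hand,
$$\sum_i|X\setminus U_i|=4a(4a+r)-(8a^2-z)=8a^2+4ar+z.$$
Subtracting twice the first sum from the second gives $\sum_ib_i\le4ar+z$.

We now sum over the gadgets and use $n\le14am$ and $\sqrt\Delta\le3\sqrt a$. The total imbalance is at most
$$4amr+2s+10\le96c\cdot ma^{3/2}+12am+10<ma^{3/2}/400$$
for large $a$. By Claims 5.1 and 5.2, the algorithm therefore succeeds with probability at most $0.02+0.1<2/3$, a contradiction. ∎

## References

* **[AA20]** N. Alon and S. Assadi. Palette sparsification beyond $(\Delta+1)$ vertex coloring. RANDOM 2020.
* **[ABKU99]** Y. Azar, A. Broder, A. Karlin, and E. Upfal. Balanced allocations. *SIAM J. Comput.* 29, 1999.
* **[ACK19]** S. Assadi, Y. Chen, and S. Khanna. Sublinear algorithms for $(\Delta+1)$ vertex coloring. SODA 2019.
* **[BDH+19]** S. Behnezhad, M. Derakhshan, M. Hajiaghayi, M. Knittel, and H. Saleh. Streaming and massively parallel algorithms for edge coloring. ESA 2019.
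* **[BMN92]** A. Bar-Noy, R. Motwani, and J. Naor. The greedy algorithm is optimal for on-line edge coloring. *Inform. Process. Lett.* 44, 1992.
* **[BR94]** M. Bellare and J. Rompel. Randomness-efficient oblivious sampling. FOCS 1994.
* **[BSVW24]** J. Blikstad, O. Svensson, R. Vintan, and D. Wajc. Online edge coloring is (nearly) as easy as offline. STOC 2024.
* **[BSVW25]** J. Blikstad, O. Svensson, R. Vintan, and D. Wajc. Online edge coloring: sharp thresholds. arXiv:2507.21560, 2025.
* **[CCZ25]** S. Chechik, H. Chen, and T. Zhang. Improved streaming edge coloring. ICALP 2025.
* **[CL21]** M. Charikar and P. Liu. Improved algorithms for edge colouring in the W-streaming model. SOSA 2021.
* **[CMZ24]** S. Chechik, D. Mukhtar, and T. Zhang. Streaming edge coloring with subquadratic palette size. ICALP 2024.
* **[CPW19]** I. R. Cohen, B. Peng, and D. Wajc. Tight bounds for online edge coloring. FOCS 2019.
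* **[CW18]** I. R. Cohen and D. Wajc. Randomized online matching in regular graphs. SODA 2018.
* **[GS24]** P. Ghosh and M. Stoeckl. Low-memory algorithms for online edge coloring. ICALP 2024.
* **[Kah96]** J. Kahn. Asymptotically good list-colorings. *J. Combin. Theory Ser. A* 73, 1996.
* **[MG92]** J. Misra and D. Gries. A constructive proof of Vizing's theorem. *Inform. Process. Lett.* 41, 1992.
* **[Rag88]** P. Raghavan. Probabilistic construction of deterministic algorithms: approximating packing integer programs. *J. Comput. System Sci.* 37, 1988.
* **[SB24]** M. Saneian and S. Behnezhad. Streaming edge coloring with asymptotically optimal colors. ICALP 2024.
* **[Viz64]** V. G. Vizing. On an estimate of the chromatic class of a $p$-graph. *Diskret. Analiz* 3, 1964.
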